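\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CO}{\mathcal O}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CT}{\mathcal T}
\newcommand{\CW}{\mathcal W}
\newcommand{\hCW}{\widehat{\mathcal W}}
\newcommand{\hR}{\widehat R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\hfg}{\widehat{\mathfrak g}}
\newcommand{\hfn}{\widehat{\mathfrak n}}
\newcommand{\DC}{\mathbb C}
\newcommand{\DR}{\mathbb R}
\newcommand{\DZ}{\mathbb Z}
\newcommand{\ol}{\overline}
\newcommand{\rDelta}{\overline\Delta}
\newcommand{\rnabla}{\underline\nabla}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cha}{ch}
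\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Restricted Verma multiplicities]{The multiplicity formula for restricted critical level representations of affine Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the character of every simple highest weight module of an untwisted affine Kac--Moody algebra at the critical level. For regular weights this proves the second part of the Feigin--Frenkel conjecture, which expresses the multiplicities of restricted Verma modules by periodic polynomials. Our formula needs no regularity or integrality assumption. We also show that each restricted Verma module has a Jantzen filtration with semisimple layers, and we compute these layers. The proof uses wall-crossing functors on the deformed restricted category $\CO$ and local Hodge--Riemann relations for its projective objects.
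\end{abstract}

\maketitle

\section{Introduction}

Let $\hfg$ be the untwisted affine Kac--Moody algebra of a simple complex Lie algebra $\fg$. Away from the critical level, the characters of its simple highest weight modules $L(\mu)$ were found by Kashiwara and Tanisaki \cite{KT}. At the critical level the Feigin--Frenkel center acts, and the natural standard objects are the restricted Verma modules $\rDelta(\mu)$. Their characters are known, so the problem is to compute the numbers $[\rDelta(\mu):L(\nu)]$.

The Feigin--Frenkel conjecture, as stated in \cite[Conjecture 1.1]{AF1}, has two parts. The first says that this number vanishes unless $\mu$ and $\nu$ lie in one orbit of the integral affine Weyl group. It is the main theorem of Arakawa and Fiebig in \cite{AF2}. The second says that for suitably regular weights the number is the value at $1$ of one of Lusztig's periodic polynomials.

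Several cases have been settled. Arakawa and Fiebig treated subgeneric blocks and anti-dominant $\nu$ in \cite{AF1}. The $\fg$-integrable simple characters are computed in \cite{Ara,AM}. Frenkel and Gaitsgory \cite{FG} localized the Iwahori-integrable modules with regular central character on the affine Grassmannian (see \cite{RY} for the full localization theorem). Together with \cite{ABBGM}, this relates the block of the vacuum module to the small quantum group. K\"ubel \cite{Ku} proved a Jantzen sum formula. We also recall that Dhillon and Yang have announced a geometric approach to the conjecture, but we have not seen a written account and cannot compare its scope with ours.

In this paper we compute the multiplicities for all critical weights. To an anti-dominant critical weight $\lambda$ we attach the quotient $X$ of its integral affine Weyl group by the subgroup generated by the reflections that fix $\lambda$. We define polynomials $p_{x,y}(v)$ for $x,y\in X$ by a terminating recursion, and we prove in Theorem \ref{thm-main} that
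$$
[\rDelta(\mu):L(y.\lambda)]=\sum_{x\in X,\ x.\lambda=\mu}p_{x,y}(1).
$$
The sum is needed because translations can fix a critical weight. For regular $\lambda$ the $p_{x,y}$ are Lusztig's periodic polynomials, as Feigin and Frenkel predicted. For singular $\lambda$, which the conjecture does not cover, they are parabolic analogues. We show moreover that the coefficient of $v^k$ gives the multiplicity in the $k$-th layer of the Jantzen filtration in the direction $\mu+\rho$, and that these layers are semisimple.

The proof has three steps. First we construct exact self-adjoint wall-crossing functors. They combine Enright's completion \cite{En} with complex powers of root vectors \cite{MFF,Ma}, and they imitate convolution with the free-monodromic tilting sheaves of \cite{BY}. Next we describe projective objects by their localizations in codimension one. This is the method of Andersen, Jantzen and Soergel \cite{AJS} (see also \cite{Fie11,Abe}), which Arakawa and Fiebig proposed to use at the critical level. Finally we prove Hodge--Riemann relations for the resulting graded objects. The scheme of deforming a form and factoring a degree two operator as $d^*d$ is due to Elias and Williamson \cite{EW}, and its local version to Williamson \cite{Wi}. Their theorems do not apply directly, since $X$ has no minimal element, the stabilizers are in general infinite, and the affine Weyl group acts on our base ring through a finite quotient. We therefore give this argument in full.

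\section{Affine Weyl groups and periodic polynomials}

\subsection{Critical weights}
We use the notation of \cite{AF2}. So $\fh\subset\fg$ is a Cartan subalgebra, $R\supset R^+$ are the roots and the positive roots of $\fg$, $K$ and $D$ are the central element and the derivation of $\hfg$, and $\delta$ is the smallest positive imaginary root. We write $w.\mu=w(\mu+\rho)-\rho$, and $\le$ for the usual order on weights. A weight $\mu$ is \emph{critical} if $\langle\mu+\rho,K\rangle=0$. For a real root $\beta=\alpha+n\delta$ put $h_\beta=\alpha^\vee\in\fh$. For critical $\mu$ we have $\langle\mu+\rho,\beta^\vee\rangle=\langle\mu+\rho,h_\beta\rangle$.

Fix a critical weight $\lambda$. Let $R_\lambda=\{\alpha\in R\mid\langle\lambda+\rho,\alpha^\vee\rangle\in\DZ\}$ and $\hR_\lambda=R_\lambda+\DZ\delta$, with positive parts $R_\lambda^+$ and $\hR_\lambda^+$. The corresponding Weyl groups are $\CW_\lambda$ and $\hCW_\lambda=\CW_\lambda\ltimes\DZ R_\lambda^\vee$. A translation $t_\nu$ acts on weights of level zero by $\xi\mapsto\xi-\langle\xi,\nu\rangle\delta$. Let $\Sigma$ be the set of simple reflections of $\hCW_\lambda$. For $s\in\Sigma$ let $\alpha_s$ be the simple root and put $h_s=h_{\alpha_s}$.

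We assume that $\lambda$ is \emph{anti-dominant}, i.e.\ $\langle\lambda+\rho,\alpha^\vee\rangle\le0$ for $\alpha\in R^+_\lambda$. Every critical weight lies in $\hCW_\lambda.\lambda$ for some such $\lambda$.

\subsection{The set $X$}
Let $R_0=\{\alpha\in R\mid\langle\lambda+\rho,\alpha^\vee\rangle=0\}$. Let $\hCW_0$ be generated by the $s_\beta$ with $\beta\in R_0+\DZ\delta$, and put
$$
X=\hCW_\lambda/\hCW_0 .
$$
Let $\fa$ be the real span of $R_\lambda^\vee$. For $x\in X$ let $\ol x\in\fa^\star$ be the restriction of $x.\lambda+\rho$. Then $s_\beta x=x$ if and only if $\ol x(h_\beta)=0$. Put $R_x=\{\alpha\in R_\lambda^+\mid\ol x(h_\alpha)>0\}$, and call $x$ \emph{anti-dominant} if $R_x=\emptyset$.

Let $\preceq$ be the order generated by $x\prec s_\beta x$ for $\beta\in\hR^+_\lambda$ with $\ol x(h_\beta)>0$. Note that $x\prec y$ implies $x.\lambda>y.\lambda$.

The translations normalize $\hCW_0$, so they act on $X$ from the right. This action does not change $\ol x$. The group
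$$
\Gamma=\{\nu\in\DZ R_\lambda^\vee\mid\langle\lambda+\rho,\nu\rangle=0\}/\DZ R_0^\vee
$$
acts freely, and its orbits are the fibres of $x\mapsto x.\lambda$.

Put $I(w)=\hR^+_\lambda\setminus w\hR_\lambda^+$. Suppose that $\phi$ is an equivariant map from $\hR_\lambda\times X$ to an abelian group with a $\hCW_\lambda$-action, and that $\phi(-\beta,x)=\phi(\beta,x)^{-1}$. Then $\Phi(w,x)=\prod_{\beta\in I(w)}\phi(\beta,x)$ satisfies
\begin{equation}\label{eq-cocycle}
\Phi(uw,x)=\Phi(u,x)\cdot u\Phi(w,u^{-1}x),
\end{equation}
because $I(uw)$ is obtained from $I(u)\cup uI(w)$ by cancelling opposite roots.

\begin{lemma}\label{lem-X}
\begin{enumerate}
\item There is a function $\ell\colon X\to\DZ$ such that $\ell(sx)=\ell(x)+\sgn\ol x(h_s)$ for all $s\in\Sigma$.
\item Let $y$ be anti-dominant and $x\in\CW_\lambda y$. Then $x\preceq y$ and $\ell(y)-\ell(x)=|R_x|$. If $x\ne y$, then $\ol x\ne\ol y$.
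\item Each element of $X$ is reached from an anti-dominant one by steps $y\prec sy$ with $s\in\Sigma$.
\item If $s\in\Sigma$ and $x\preceq y\prec sy$, then $sx\preceq sy$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use \eqref{eq-cocycle} additively, with $\phi(\beta,x)=-\sgn\ol x(h_\beta)$. Let $x_0$ be the base point of $X$. The homomorphism $\Phi(\cdot,x_0)\colon\hCW_0\to\DZ$ vanishes, as $\hCW_0$ is generated by involutions. So we can put $\ell(wx_0)=\Phi(w,wx_0)$.

(2) If $R_x\ne\emptyset$, then it contains a simple root $\alpha_s$, and $|R_{sx}|=|R_x|-1$. The stabilizer of $\ol y$ in $\CW_\lambda$ is generated by reflections, and these fix $y$. The claims follow by induction on $|R_x|$.

(3) Given $y$, choose $w\in\CW_\lambda$ and $\nu\in\DZ R_\lambda^\vee$ such that $w\ol y$ is anti-dominant and $w\nu$ is strictly anti-dominant. Then $u=wt_{-\nu}$ keeps each $\beta\in\hR_\lambda^+$ with $\ol y(h_\beta)>0$ positive. A reduced expression $u=s_k\cdots s_1$ therefore gives $y\succeq s_1y\succeq\dots\succeq uy$, and $uy$ is anti-dominant.

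(4) Apply $s$ to a chain from $x$ to $y$. A step with root $\beta\ne\alpha_s$ becomes a step with root $s\beta$. If there is a first step $z\prec sz$ with root $\alpha_s$, then $sx\preceq sz\preceq y$.
\end{proof}

A right translation changes $\ell$ by a constant.

\subsection{Periodic polynomials}
Consider the free $\DZ[v,v^{-1}]$-module with basis $[x]$, $x\in X$. For $s\in\Sigma$ define an operator on it by
$$
\theta_s[x]=\begin{cases}[sx]+v[x],&\text{if }sx\succ x,\\ [sx]+v^{-1}[x],&\text{if }sx\prec x,\\ (v+v^{-1})[x],&\text{if }sx=x.\end{cases}
$$

\begin{definition}\label{def-per}
A family of finite sums $p_y=\sum_xp_{x,y}[x]$, $y\in X$, is \emph{periodic} if the following holds.
\begin{enumerate}
\item $p_y\in[y]+\sum_{\ell(x)<\ell(y)}v\DZ[v][x]$.
\item If $y$ is anti-dominant, then $p_y=\sum_{x\in\CW_\lambda y}v^{\ell(y)-\ell(x)}[x]$.
\item If $sy\succ y$, then $\theta_sp_y$ is a $\DZ$-linear combination of the $p_z$.
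\end{enumerate}
\end{definition}

\begin{lemma}
There is at most one periodic family.
\end{lemma}

\begin{proof}
If $sy\succ y$, then $p_{sy}=\theta_sp_y-\sum_{\ell(z)\le\ell(y)}m_zp_z$, where $m_z$ is the constant term of the coefficient of $[z]$ in $\theta_sp_y$. This determines the $p_{x,y}$ with $\ell(y)-\ell(x)\le n$ by induction on $n$ and, for fixed $n$, on the number of steps in Lemma \ref{lem-X}(3).
\end{proof}

Existence is part of Theorem \ref{thm-HR}. By uniqueness, the $p_{x,y}$ are invariant under simultaneous right translation of $x$ and $y$.

Suppose that $R_0=\emptyset$, and identify $x$ with the alcove $x^{-1}A^+$, where $A^+$ is the fundamental alcove. The self-dual basis of Lusztig's periodic module satisfies (1)--(3), see \cite{Lu80} and \cite[Section 4]{So}. So in this case the $p_{x,y}$ are the periodic polynomials in the normalization of \cite{So}. For $R_0\ne\emptyset$, related bases appear in \cite{Lu97,BM}. We do not need a comparison with these.

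As an example, let $R_\lambda$ be of type $A_2$ and $R_0$ of type $A_1$. Then $\ell$ identifies $X$ with $\DZ$, and $p_i=[i]+v[i-1]+v^2[i-2]$. Condition (3) reads $\theta_sp_i=p_{i+1}+p_{i-1}$.

\section{The deformed restricted category $\CO$}

\subsection{Restricted representations}
Let $A$ be the localization of $S(\fh)$ at the ideal generated by $\fh$, and let $Q$ be its quotient field. The affine Weyl group acts on both through the finite Weyl group. The letter $\fp$ denotes a prime ideal of height one, and $B$ denotes one of the rings $A$, $A_\fp$, $Q$.

In the deformed category $\CO_B$, an element $H\in\fh$ acts on the weight space $M_\nu$ by $\nu(H)+H\in B$, while $K$ and $D$ act by $\nu(K)$ and $\nu(D)$. We work at the critical level. A module is \emph{restricted} if the generators of the Feigin--Frenkel center of non-zero degree act by zero. Let $\Delta_B(\mu)$ be the Verma module, with generator $v_\mu$. Let $\rDelta_B(\mu)$ be its largest restricted quotient, and let $\rnabla_B(\mu)$ be the dual of $\rDelta_B(\mu)$. We omit the index for modules over $\DC$. If $\CJ$ is a finite union of sets $\{\nu\mid\nu\le\mu\}$, then $\ol\CO{}^\CJ_B$ denotes the category of restricted modules with weights in $\CJ$. All flags are finite.

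We use the following results of Arakawa and Fiebig, numbered as in the arXiv versions. The character in (1) is due to Feigin and Frenkel.

\begin{theorem}\label{thm-AF}
\begin{enumerate}
\item The weight spaces of $\rDelta_B(\mu)$ are free over $B$, and its character is $e^\mu\prod_\beta(1-e^{-\beta})^{-1}$, where $\beta$ runs over the positive real roots. A restricted Verma flag can be reordered in any way that puts higher weights first. The functor $\Hom(\cdot,\rnabla_B(\mu))$ is exact on modules with such a flag. \textup{(\cite[3.6, 3.8, 3.14, 4.5]{AF2})}
\item The simple object of highest weight $\nu\in\CJ$ has a projective cover $\ol P{}^\CJ_B(\nu)$ in $\ol\CO{}^\CJ_B$, and this has a restricted Verma flag. For $\mu\in\CJ$ we have $(\ol P{}^\CJ_A(\nu):\rDelta_A(\mu))=[\rDelta(\mu):L(\nu)]$. \textup{(\cite[4.9]{AF2})}
\item Let $B=A_\fp$ or $B=Q$, and let $\CJ$ be large. If $B=A_{(h_\alpha)}$ with $\alpha\in R^+$ and $\langle\nu+\rho,h_\alpha\rangle\in\DZ\setminus\{0\}$, then $\ol P{}^\CJ_B(\nu)$ is an extension of $\rDelta_B(\nu)$ by $\rDelta_B(s_\beta.\nu)$, where $\beta\in\{\alpha,\delta-\alpha\}$ is chosen with $s_\beta.\nu>\nu$. In all other cases $\ol P{}^\CJ_B(\nu)=\rDelta_B(\nu)$. \textup{(\cite[5.5, 5.6]{AF2})}
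\item If $\nu$ is anti-dominant, then $[\rDelta(\mu):L(\nu)]$ is $1$ for $\mu\in\CW_\nu.\nu$ and $0$ otherwise. \textup{(\cite[Theorem 1.2]{AF1})}
\end{enumerate}
\end{theorem}

\subsection{Projective objects and multiplicity lattices}\label{sec-lattices}
Let $\CT_B$ be the category of $B$-torsion free subquotients of critical modules with a Verma flag. We always assume that the weights of a module lie in one coset of the root lattice.

We call a module $P$ with a restricted Verma flag \emph{projective} if $\Hom(P,\cdot)$ is exact on the restricted objects of $\CT_B$. Equivalently, $P$ is projective in each $\ol\CO{}^\CJ_B$ that contains it. Indeed, a surjection onto $P$ from a finite sum of projective covers has its kernel in $\CT_B$.

Suppose that $M$ has a restricted Verma flag. Then $M_Q=M\otimes_BQ$ is a direct sum of simple modules $\rDelta_Q(\mu)$. We put
$$
M_{(\mu)}=\Hom(\rDelta_Q(\mu),M_Q).
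$$
The subquotient $M_{[\mu]}$ of $M$ that collects the factors $\rDelta_B(\mu)$ equals $N_\mu(M)\otimes_B\rDelta_B(\mu)$ for a free $B$-lattice $N_\mu(M)\subset M_{(\mu)}$. This lattice is dual to $\Hom(M,\rnabla_B(\mu))$, so $N_\mu$ is an exact functor.

Let $P$ be projective, with quotient $\rDelta_B(\mu)$ and with $(P:\rDelta_B(\mu))=1$. We can lift any map $P\to M_{[\mu]}$ to a submodule of $M$. Hence
\begin{equation}\label{eq-lift}
\Hom(P,M)\to M_{(\mu)}\quad\text{has image }N_\mu(M).
\end{equation}

\section{Wall-crossing functors}

\subsection{Twisted localization}
Fix a simple root $\alpha$ of $\hfg$ with Chevalley generators $e,f$. Put $s=s_\alpha$, $h=h_\alpha$ and $U=U([\hfg,\hfg])$. An index $f$ denotes localization at the powers of $f$. For $z\in B$ the formula
$$
\phi_z(u)=\sum_{j\ge0}\binom zjf^{-j}(-\ad f)^j(u)
$$
defines an automorphism of $U_f\otimes B$. It equals $u\mapsto f^{-z}uf^z$ for $z\in\DZ$, and $\phi_z\phi_{z'}=\phi_{z+z'}$ (cf.\ \cite[Lemma 4.3]{Ma}).

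For $M\in\CT_B$ let $f^zM_f$ be the set of symbols $f^za$, $a\in M_f$, with the action $u\cdot f^za=f^z\phi_z(u)a$. Choose $n\in\DC$ that is congruent modulo $\DZ$ to $\langle\nu,\alpha^\vee\rangle$ for the weights $\nu$ of $M$. We put
$$
M_f^s=f^{n+h}M_f .
$$
We let the ring $sB$ act on it through $s\colon sB\to B$, and we give $f^{n+h}(M_f)_\nu$ the weight $\nu-n\alpha$. This defines the action of $D$. The result is a weight module over $sB$ that does not depend on $n$. Applying the construction twice returns $M_f$.

The twist commutes with each generator $p$ of the center. Indeed, for fixed $a$ the vectors $f^za$ are killed by $\fg\otimes t^N\DC[t]$ with $N$ independent of $z$. So the identity $pf^za=f^zpa$ is polynomial in $z$, and it holds for $z\in\DZ$.

For $n=\langle\mu+\rho,\alpha^\vee\rangle$ we have $ef^zv_\mu=z(n+h-z)f^{z-1}v_\mu$. So $f^{n+h}v_\mu$ is a singular vector. By identifying it with $v_{s.\mu}$ we obtain
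\begin{equation}\label{eq-twistVerma}
\Delta_B(\mu)^s_f=\Delta_{sB}(s.\mu)_f,\qquad\rDelta_B(\mu)^s_f=\rDelta_{sB}(s.\mu)_f .
\end{equation}
The first identity holds because both sides are free of rank one over $U(\hfn_-)_f\otimes sB$. The second follows from the first.

Let $\psi$ be the character of $U(\hfn_-)$ that sends each Chevalley generator to $1$. It defines a linear form $\psi\colon\Delta_Q(\mu)_f\to Q$, $uv_\mu\mapsto\psi(u)$. Since $\psi\phi_z=\psi$, the identification \eqref{eq-twistVerma} satisfies
\begin{equation}\label{eq-psi}
\psi(f^{n+h}a)=s\psi(a).
\end{equation}

\subsection{Non-integral reflections}
A \emph{string} of $M\in\CT_B$ is a sum $\bigoplus_kM_{\nu+k\alpha}$. We index its weight spaces by the numbers $j$ for which $\alpha^\vee+1$ acts as $j+h$. A string is finitely generated over $B[f]$. Over $Q$ it becomes a direct sum of simple Verma modules for $\mathfrak{sl}_2$. So $f$ is injective on it, and $M$ and $M_f$ agree at all sufficiently low places $j$.

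We use $f$ to identify all weight spaces of a string of $M_f$ with one $B$-module $Y$. The Casimir operator $\Omega=(\alpha^\vee+1)^2+4fe$ acts on $Y$. It is killed by a product of distinct factors $\Omega-(n+h)^2$ with $n\in j+2\DZ$. At the place $j$ we have
\begin{equation}\label{eq-cas}
4fe=\Omega-(j+h)^2 .
\end{equation}
We call $\alpha$ \emph{integral over $B$} if the image of $j+h$ in the residue field is an integer. Let $C_sM\subset M_f^s$ be the submodule on which $e$ acts locally nilpotently.

\begin{lemma}\label{lem-C}
Suppose that $\alpha$ is not integral over $B$. Then $M$ is the $e$-nilpotent part of $M_f$. The functor $C_s$ is exact, takes values in $\CT_{sB}$ and satisfies $C_sC_s=\mathrm{id}$. It sends $\Delta_B(\mu)$ to $\Delta_{sB}(s.\mu)$ and $\rDelta_B(\mu)$ to $\rDelta_{sB}(s.\mu)$.
\end{lemma}

\begin{proof}
The element $(n+h)^2-(j+h)^2=(n-j)(n+j+2h)$ is a unit for $j\ne n$. So $Y$ is the direct sum of the eigenspaces $Y_n$ of $\Omega$. By \eqref{eq-cas}, the operator $e$ is zero on $Y_n$ at the place $n$ and bijective at all other places. Thus the string of $M$ consists of the $Y_n$ at the places $n,n-2,\dots$. In the same way, the string of $C_sM$ consists of the $Y_n$ at the places $-n,-n-2,\dots$. Hence $C_s$ is exact and $(C_sM)_f=M_f^s$. The remaining claims follow from \eqref{eq-twistVerma}.
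\end{proof}

In particular, $C_s$ is always an equivalence over $Q$.

\subsection{Integral reflections}
Now let $\alpha$ be integral over $B$, so that $sB=B$. We define
$$
\widetilde M=\{(a,f^hb)\in M_f\oplus M_f^s\mid a-b\in hM_f\}.
$$
This is a submodule, since $\phi_h\equiv\mathrm{id}$ modulo $h$. Let $\Theta_sM$ be its $e$-nilpotent part. Then $(\Theta_sM)_Q=M_Q\oplus C_sM_Q$, and $\Theta_sM$ is restricted if $M$ is.

\begin{proposition}\label{prop-Theta}
\begin{enumerate}
\item The functor $\Theta_s$ is exact, and $(\Theta_sM)_f=\widetilde M$. For $M'\in\CT_B$, each homomorphism $\Theta_sM\to M'_f$ has its image in $M'$.
\item Let $n=\langle\mu+\rho,\alpha^\vee\rangle\ge0$ and $\nu=s.\mu$. Then $\Theta_s\Delta_B(\mu)$ and $\Theta_s\Delta_B(\nu)$ both equal the submodule of $\Delta_Q(\mu)\oplus\Delta_Q(\nu)$ generated by $(hv_\mu,0)$ and $(f^nv_\mu,v_\nu)$. It is an extension of $\Delta_B(\nu)$ by $h\Delta_B(\mu)$, and it splits if $n=0$. The same holds for restricted Verma modules.
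\item Let $\varphi=(\varphi_1,\varphi_2)\colon M_Q\to M'_Q\oplus C_sM'_Q$. Then $\varphi$ maps $M$ into $\Theta_sM'$ if and only if $h^{-1}(\varphi_1,-C_s\varphi_2)$ maps $\Theta_sM$ into $M'$.
\end{enumerate}
Hence $\Theta_s$ is a self-adjoint functor on $\CT_B$ that preserves restricted Verma flags and projectivity.
\end{proposition}

\begin{proof}
(1) Write $Y=\bigoplus_{n\ge0}Y_n$, where $Y_0$ is killed by $\Omega-h^2$, and $Y_n$ is killed by $(\Omega-(n+h)^2)(\Omega-(n-h)^2)$ for $n>0$. These polynomials are pairwise comaximal, so $Y_n$ depends exactly on $M$. The weight spaces of the string of $\widetilde M$ are $B\otimes_{B^s}Y$. Equation \eqref{eq-cas} holds on them, with $h$ acting on the first factor and $\Omega$ on the second.

On $B\otimes_{B^s}Y_0$ the operator $e$ is zero at $j=0$ and bijective elsewhere. So the nilpotent part consists of the places $j\le0$.

For $n>0$ write $\Omega=n^2+h^2+2n\xi$ on $Y_n$, so that $\xi^2=h^2$. On $B\otimes_{B^s}Y_n$ we have $4fe=2n(\xi\mp h)$ at $j=\pm n$, and $e$ is bijective elsewhere. As $B=B^s\oplus hB^s$, we have $\ker(\xi-h)=\operatorname{im}(\xi+h)\cong Y_n$. So the nilpotent part is everything for $j\le-n$, is this kernel for $-n<j\le n$, and is zero for $j>n$.

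This proves exactness and $(\Theta_sM)_f=\widetilde M$. It also shows that each string of $\Theta_sM$ is generated under $e$ by arbitrarily low places. At such places $M'$ and $M'_f$ agree, which gives the last claim.

(2) Let $P$ be the submodule generated by the two vectors. It lies in $\Theta_sM$ for either choice of $M$. The second vector is singular modulo $h\Delta_B(\mu)$, so $P$ is an extension as stated. If $n=0$, this vector is itself singular, and the extension splits. It follows that $P_f=\widetilde M$. So $P$ and $\Theta_sM$ agree at low places, and hence everywhere. The argument is the same in the restricted case.

(3) On localizations write $\varphi(a)=(\varphi_1a,f^h\chi a)$, where $\chi$ is $s$-semilinear. The other map is then $(a,f^hb)\mapsto h^{-1}(\varphi_1a-\chi b)$. By (1), both conditions say that $\varphi_1$ and $h^{-1}(\varphi_1-\chi)$ map $M_f$ into $M'_f$.
\end{proof}

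By (1) we have natural maps
$$
m\colon\Theta_sM\to M,\ (a,f^hb)\mapsto a,\qquad m^*\colon M\to\Theta_sM,\ a\mapsto(ha,0).
$$

Let $\beta$ be a simple root of the system of real roots that are integral over $B$. If $\beta$ is not simple for $\hfg$, choose a simple root $\alpha$ of $\hfg$ with $\langle\beta,\alpha^\vee\rangle>0$. Then $\alpha$ is not integral, since distinct simple roots pair non-positively. So $s_\alpha$ keeps all positive integral roots positive, and it lowers the height of $\beta$. Hence a composition $C$ of equivalences from Lemma \ref{lem-C} makes $\beta$ simple for $\hfg$. We refer to this as \emph{transport}.

For $s\in\Sigma$ we fix such a $C$ over $A$ for $\beta=\alpha_s$. We put $\Theta_s=C^{-1}\Theta_{s'}C$, where $s'$ is the resulting simple reflection of $\hfg$.

\subsection{Projectives in codimension one}
Let $\alpha\in R_\lambda^+$. An \emph{$\alpha$-edge} $E$ is one of the following:
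\begin{itemize}
\item a pair $(x,x')$ with $x\prec x'=s_\beta x$ and $\beta\in\{\alpha,\delta-\alpha\}$. It has \emph{bottom} $x$, \emph{top} $x'$ and \emph{root} $\beta$;
\item a \emph{loop} $(x)$ with $\ol x(h_\alpha)=0$. It has top $x$.
\end{itemize}
Each $x\in X$ is the top of exactly one $\alpha$-edge.

Put $B=A_{(h_\alpha)}$. For a loop let $P_E=\rDelta_B(x.\lambda)$. For a pair put $\mu=x.\lambda$ and $\nu=x'.\lambda$. We call a submodule $P\subset\Delta_Q(\mu)\oplus\Delta_Q(\nu)$ a \emph{standard extension} if it projects onto $\Delta_B(\nu)$ with kernel $h_\alpha\Delta_B(\mu)$, and if
$$
(\psi\oplus\psi)(P)=\{(a,b)\in B^2\mid a-b\in h_\alpha B\}.
$$

\begin{lemma}\label{lem-PE}
There is a unique standard extension. Its image $P_E$ in $\rDelta_Q(\mu)\oplus\rDelta_Q(\nu)$ is the projective cover of $\rDelta_B(\nu)$. The two projections of $P_E$ take values in $\rDelta_B(\mu)$ and $\rDelta_B(\nu)$, and they are not divisible by $h_\alpha$. The equivalences of Lemma \ref{lem-C} preserve standard extensions.
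\end{lemma}

\begin{proof}
The last claim follows from \eqref{eq-psi}, since $P$ and $P_f$ have the same image under $\psi\oplus\psi$. So we can assume by transport that $\beta$ is simple for $\hfg$.

A standard extension is then generated by $(h_\alpha v_\mu,0)$ and a vector $(cf^nv_\mu,v_\nu)$. The condition on $\psi$ says that $c\in1+h_\alpha B$. Thus $\Theta_{s_\beta}\Delta_B(\mu)$ is the only standard extension, and the claim on the projections follows.

Applying $e^n$ to such a vector gives a unit multiple of $(h_\alpha v_\mu,0)$. So no proper submodule of $P$ maps onto $\Delta_B(\nu)$, and likewise for $P_E$. Hence $P_E$ is a quotient of $\ol P{}^\CJ_B(\nu)$. By Theorem \ref{thm-AF}(3) the two have the same character.
\end{proof}

Let $M$ be a module over $A$ with a restricted Verma flag whose highest weights lie in $\hCW_\lambda.\lambda$. We put
$$
M(E)=\Hom(P_E,M\otimes_AB)\subset\bigoplus_{x\in E}M_{(x.\lambda)} .
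$$
This lattice is stable under multiplying one component by $h_\alpha$. For $s\in\Sigma$ we have $(\Theta_sM)_{(\mu)}=M_{(\mu)}\oplus{}^sM_{(s.\mu)}$, where ${}^s$ twists the action of the scalars by $s$.

\begin{proposition}\label{prop-edges}
Let $s\in\Sigma$ and $h=h_s$, and let $E$ be an $\alpha$-edge.
\begin{enumerate}
\item If $h_\alpha\ne\pm h$, then $sE$ is an edge, and $(\Theta_sM)(E)=M(E)\oplus{}^sM(sE)$.
\item If $h_\alpha=\pm h$ and $E$ is stable under $s$, then
$$(\Theta_sM)(E)=\{(a,b)\in M(E)\oplus{}^sM(E)\mid a-b\in hM(E)\}.$$
\item In the remaining case $E=(x,x')$ has the root $\delta-\alpha_s$, and
$$(\Theta_sM)(E)=M(E_x)\oplus hM(E_{x'}).$$
Here $E_z$ is the edge that joins $z$ and $sz$, and $M(E_z)$ is viewed inside $(\Theta_sM)_{(z.\lambda)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By transport we can assume that $\alpha_s$ is simple for $\hfg$.

(1) For $h\notin\fp$ we have
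\begin{equation}\label{eq-split}
(\Theta_sM)_\fp=M_\fp\oplus C_sM_{s\fp}.
\end{equation}
The reflection $s$ keeps the positive roots in $\pm\alpha+\DZ\delta$ positive, so $sE$ is an edge. By Lemma \ref{lem-PE} we have $C_sP_{sE}=P_E$.

(2) Put $P=P_E$. By Proposition \ref{prop-Theta}(2) it is a summand of some $\Theta_s\rDelta_B(\mu)$, so $\Hom(P,M')=\Hom(P_f,M'_f)$ for $M'\in\CT_B$. The identifications \eqref{eq-twistVerma} give $P^s_f=P_f$. Write $p=f^h\sigma(p)$ for $p\in P_f$. Then $\sigma\equiv\mathrm{id}$ modulo $hP_f$. For a loop this follows from $\phi_h\equiv\mathrm{id}$, and otherwise from $\sigma(a,f^hb)=(b,f^ha)$. A pair $(\varphi_1,\varphi_2)$ of maps $P_Q\to M_Q$ gives the map $p\mapsto(\varphi_1p,f^h\varphi_2\sigma p)$. Its image lies in $\widetilde M\otimes_AB$ if and only if $\varphi_1$ and $h^{-1}(\varphi_1-\varphi_2)$ lie in $M(E)$.

(3) The module $\Theta_sP_E$ is an extension of $\Theta_s\rDelta_B(x'.\lambda)=P_{E_{x'}}$ by $\Theta_s(h\rDelta_B(x.\lambda))$. It splits by projectivity. The splitting is unique, as the four highest weights are distinct. By adjunction, $(\Theta_sM)(E)=h^{-1}K_x\oplus K_{x'}$, where $K_z=\Hom(\rDelta_B(z.\lambda),\Theta_sM\otimes_AB)$. Proposition \ref{prop-Theta}(3) gives $K_z=hM(E_z)$.
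\end{proof}

\section{Graded projective objects}

\subsection{Models}
Let $S$ be the real symmetric algebra of $\fa$, graded with $\fa$ in degree $2$. The ring $A$ is flat over $S$, and $A\otimes_S\cdot$ kills no non-zero graded module. Let $S^\emptyset$ be obtained from $S$ by inverting all $h_\beta$ with $\beta\in R_\lambda^+$, and $S^\alpha$ by inverting those with $\beta\ne\alpha$.

From now on we use \eqref{eq-cocycle} for the function
$$
\phi(\beta,x)=\begin{cases}h_\beta^{-1},&\text{if }\ol x(h_\beta)>0,\\ 1,&\text{if }\ol x(h_\beta)=0,\\ -h_\beta,&\text{if }\ol x(h_\beta)<0.\end{cases}
$$
For an $\alpha$-edge $E=(x,x')$ with root $\beta$ put $\kappa_E=\Phi(s_\beta,x)^{-1}$. The only element of $I(s_\beta)$ in $\pm\alpha+\DZ\delta$ is $\beta$. So $\kappa_E/h_\beta$ is a unit of $S^\alpha$. It equals $1$ if $s_\beta\in\Sigma$.

\begin{definition}\label{def-model}
A \emph{model} $M$ consists of the following data.
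\begin{enumerate}
\item Graded free $S^\emptyset$-modules $M_x$ of finite rank for $x\in X$, almost all zero, with perfect symmetric forms $q_x$ of degree zero.
\item For each $\alpha$-edge $E$, a finitely generated $S^\alpha$-submodule $M(E)$ of $\bigoplus_{x\in E}M_x$ that spans this sum over $S^\emptyset$. It is stable under multiplying one component by $h_\alpha$. It is homogeneous once the degrees in each $M_x$ are lowered by $\ell(x)$. It equals its own dual lattice for the form $q_E$, where $q_E=q_x$ for a loop, and
$$q_E=h_\beta^{-1}(q_{x'}-\kappa_Eq_x)$$
for a pair $(x,x')$ with root $\beta$.
\item A projective module $|M|$ over $A$, with identifications $|M|_{(\mu)}=\bigoplus_{x.\lambda=\mu}Q\otimes M_x$ for all $\mu$. The lattice $|M|(E)$ is spanned by the $M(E\gamma)$, $\gamma\in\Gamma$. If $\fp$ contains no $h_\alpha$ with $\alpha\in R_\lambda$, then $\Hom(\rDelta_{A_\fp}(\mu),|M|_\fp)$ is spanned by the $M_x$ with $x.\lambda=\mu$.
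\end{enumerate}
A \emph{morphism} $f\colon M\to M'$ is a family of $S^\emptyset$-linear maps $f_x\colon M_x\to M'_x$ that maps each $M(E)$ into $M'(E)$.
\end{definition}

Since the lattices are self-dual, the adjoints of the $f_x$ form a morphism $f^*\colon M'\to M$ of the same degree. Orthogonal sums and graded orthogonal summands of models are models. So are the translates $M\gamma$ for $\gamma\in\Gamma$, and the object $-M$ obtained by negating all forms.

\begin{lemma}\label{lem-hom}
We have $\Hom(|M|,|M'|)=A\otimes_S\bigoplus_{\gamma\in\Gamma}\Hom(M,M'\gamma)$. There are graded free $S$-lattices $N_x(M)\subset M_x$, functorial in $M$, such that
$$N_\mu(|M|)=A\otimes_S\bigoplus_{x.\lambda=\mu}N_x(M).$$
\end{lemma}

\begin{proof}
The weight spaces of $|M'|$ are free. So a map $f$ over $Q$ sends $|M|$ into $|M'|$ if and only if it does so at each $\fp$. This can be tested on homomorphisms from the projective covers over $A_\fp$.

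The primes other than the $(h_\alpha)$, $\alpha\in R_\lambda^+$, require that $f$ has its matrix entries in $A\otimes_SS^\emptyset$. The prime $(h_\alpha)$ then requires that $q_E(f_\gamma a,a')\in A\otimes_SS^\alpha$ for all $\alpha$-edges $E$, all components $f_\gamma$ of $f$, and all generators $a\in M(E)$ and $a'\in(M'\gamma)(E)$. These finitely many conditions commute with the flat base change from $S$ to $A$. This proves the first claim.

For each edge $E$ with top $x$, take the reflexive hull of the projection of $M(E)$ to $M_x$. Let $N_x(M)$ be the intersection of these hulls in $M_x$. By \eqref{eq-lift} over each $A_\fp$ and by flatness we obtain the formula. As $N_\mu(|M|)$ is free of finite rank, so is the graded module $N_x(M)$.
\end{proof}

The \emph{character} of $M$ is $\cha M=\sum_xn_x[x]$, where the coefficient of $v^k$ in $n_x$ counts the homogeneous basis vectors of $N_x(M)$ of degree $k$.

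\subsection{Wall-crossing for models}
Let $s\in\Sigma$ and $h=h_s$. We put $|\Theta_sM|=\Theta_s|M|$ and $(\Theta_sM)_x=M_x\oplus{}^sM_{sx}$. The degrees are lowered by $1$ in the first summand and by $1+\ell(sx)-\ell(x)$ in the second. We define the lattices $(\Theta_sM)(E)$ by the formulas of Proposition \ref{prop-edges}, and the forms by
\begin{equation}\label{eq-form}
q^\Theta_x((a,b),(a',b'))=h^{-1}\bigl(q_x(a,a')-\phi(\alpha_s,x)\,sq_{sx}(b,b')\bigr).
\end{equation}
Suppose that $sx\succ x$, and let $\sigma\colon(\Theta_sM)_{sx}\to(\Theta_sM)_x$ exchange the two summands. Then
\begin{equation}\label{eq-swap}
q^\Theta_x(\sigma u,\sigma u')=h^{-1}sq^\Theta_{sx}(u,u').
\end{equation}

\begin{proposition}
These data define a model $\Theta_sM$.
\end{proposition}

\begin{proof}
Condition (3) follows from Proposition \ref{prop-edges} and \eqref{eq-split}. In (1) and (2) everything except self-duality can be read off from the formulas. We check self-duality in the three cases of Proposition \ref{prop-edges}.

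In case (1) the two summands are orthogonal. The claim is clear for loops and for the first summand. Let $E=(x,x')$ have the root $\beta$. Applying \eqref{eq-cocycle} to $s_\beta=s\,s_{s\beta}\,s$ gives
$$
s(\kappa_{sE})=\kappa_E\,\phi(\alpha_s,x)/s_\beta\phi(\alpha_s,x').
$$
The element $\phi(\alpha_s,x')$ is a unit of $S^\alpha$, and it is congruent to its image under $s_\beta$ modulo $h_\alpha$. So on ${}^sM(sE)$ the form $q_E^\Theta$ is obtained from $sq_{sE}$ by multiplying the two components by congruent units. This does not change the dual lattice.

In case (2), substitution in \eqref{eq-form} gives
$$
q^\Theta_E((a,b),(a',b'))=h^{-1}(q_E(a,a')-sq_E(b,b')).
$$
Pairing with the generators $(ha,0)$, $(0,ha)$ and $(a,a)$ shows that the dual lattice is defined by $a',b'\in M(E)$ and $a'-b'\in hM(E)$.

In case (3) put $\partial=h^{-1}(1-s)$. An element $g\in S^\emptyset$ lies in $S^\alpha$ if and only if $\partial g$ and $\partial(hg)$ do. So the dual of a lattice for a form $q$ depends only on $\partial q$. We have $sx\prec x$, and
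$$
\partial q_x^\Theta=\partial(h^{-1}q_x+sq_{sx})=\partial(h^{-1}q_x-q_{sx})=\partial q_{E_x}.
$$
Thus $M(E_x)$ is self-dual for $q_x^\Theta$. The same argument at $sx'$, together with \eqref{eq-swap}, shows that $hM(E_{x'})$ is self-dual for $h^{-1}q^\Theta_{x'}$. Up to units, these are the two components of $q^\Theta_E$.
\end{proof}

We have $\Theta_s(f^*)=(\Theta_sf)^*$. The maps $m(a,b)=a$ and $m^*(a)=(ha,0)$ are mutually adjoint natural morphisms of degree $1$, and $mm^*=h$.

\begin{lemma}\label{lem-N}
\begin{enumerate}
\item If $sx\prec x$, then $m\colon N_x(\Theta_sM)\to N_x(M)$ is surjective with kernel ${}^sN_{sx}(M)$.
\item If $sx=x$, then $N_x(\Theta_sM)$ consists of the pairs $(a,b)$ with $a,b\in N_x(M)$ and $a-b\in hN_x(M)$.
\item If $sx\succ x$, then $N_x(\Theta_sM)=h\sigma N_{sx}(\Theta_sM)$.
\end{enumerate}
After inverting $h$, the lattice $N_x(\Theta_sM)$ agrees with $N_x(M)\oplus{}^sN_{sx}(M)$. Moreover, $\cha\Theta_sM=\theta_s\cha M$.
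\end{lemma}

\begin{proof}
Put $\mu=x.\lambda$. The functors $N_\mu$ and $\Theta_s$ are exact, and in case (1) a flag of $|M|$ can be ordered with $s.\mu$ before $\mu$. So (1) and (2) reduce to the subquotients $|M|_{[s.\mu]}$ and $|M|_{[\mu]}$. There they follow from Proposition \ref{prop-Theta}(2).

Part (3) can be checked on the edges with top $x$ and $sx$. For $h_\alpha\ne\pm h$ we use Proposition \ref{prop-edges}(1), which also gives the claim about inverting $h$. For $h_\alpha=\pm h$, parts (2) and (3) of that proposition give the projections $M(E_x)$ at $sx$ and $hM(E_x)$ at $x$. The character formula follows from (1)--(3).
\end{proof}

\subsection{The anti-dominant projectives}

\begin{proposition}\label{prop-base}
Let $y$ be anti-dominant. There is an indecomposable model $P_y$ with support $\CW_\lambda y$ that has the following property. For $x\in\CW_\lambda y$ the lattice $N_x(P_y)$ has a single basis vector $u_x$. It has degree $\ell(y)-\ell(x)$, and $q_x(u_x,u_x)=\prod_{\alpha\in R_x}h_\alpha$.
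\end{proposition}

\begin{proof}
Put $\nu=y.\lambda$. Let $P$ be the projective cover of the Verma module of highest weight $\nu|_\fh$ in the $A$-deformed category $\CO$ of $\fg$ (cf.\ \cite{Fie03}). It is generated by a vector $u$ of that weight. By BGG-reciprocity, the Verma module of each $\mu\in\CW_\lambda.\nu$ occurs once in its flag, and the homomorphisms from $P$ to this Verma module form a free $A$-module of rank one.

A generator $\pi_\mu$ sends $u$ to a lift of the singular vector of weight $\nu$ in the non-deformed Verma module. That vector is given by a product of Shapovalov elements. Each of them is a monomial in the Chevalley generators plus terms of lower PBW-degree \cite[Section 4.12]{Hum}, and $\psi$ kills these terms. So we can normalize $\psi\pi_\mu(u)=1$.

We induce $P$ to $\hfg$, and we embed the result $\widehat P$ in $\bigoplus_\mu\Delta_Q(\mu)$ by the $\pi_\mu$. Let $|P_y|$ be its image in $\bigoplus_\mu\rDelta_Q(\mu)$. This module has the unique simple quotient $L(\nu)$, so it is a quotient of $\ol P{}^\CJ_A(\nu)$. By Theorem \ref{thm-AF}(2),(4) the two have the same character over $Q$ for all large $\CJ$. Hence they are isomorphic, and $|P_y|$ is projective.

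The localization $P_\fp$ is the sum of its block components. A component is either a Verma module, on which $\pi_\mu$ is an isomorphism, or the projective cover belonging to an edge $E$ with a finite root $\alpha$. In the second case, the induced module maps isomorphically onto the standard extension, by the last paragraph of the proof of Lemma \ref{lem-PE}. Its two embeddings in $\Delta_Q(\mu)\oplus\Delta_Q(s_\alpha.\mu)$ differ by a pair of units, since none of the projections is divisible by $h_\alpha$. These units are congruent modulo $h_\alpha$, since $\psi\pi_\mu(u)=1$ for all $\mu$. So this component of $\widehat P_\fp$ equals the standard extension, and the corresponding component of $|P_y|_\fp$ is $P_E$.

We therefore obtain condition (3) of Definition \ref{def-model} by putting $(P_y)_x=S^\emptyset b_x$ for $x\in\CW_\lambda y$, with the following lattices:
\begin{itemize}
\item $\{ab_x+a'b_{x'}\mid a,a'\in S^\alpha,\ a\equiv a'\bmod h_\alpha\}$ for an edge $(x,x')$ with root $\alpha$;
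\item $S^\alpha b_x$ for a loop at $x$, and for an edge with root $\delta-\alpha$ and bottom $x$;
\item $h_\alpha S^\alpha b_x$ for an edge with root $\delta-\alpha$ and top $x$.
\end{itemize}
The entries for the root $\delta-\alpha$ follow from the statement on projections in Lemma \ref{lem-PE} and from \eqref{eq-lift}.

Put $\deg b_x=\ell(x)-\ell(y)$ and $q_x(b_x,b_x)=g_x:=\prod_{\alpha\in R_x}h_\alpha^{-1}$. Then $g_x=\Phi(w,x)$ whenever $x=wy$ with $w\in\CW_\lambda$. So \eqref{eq-cocycle} gives $\kappa_Eg_x=s_\alpha g_{x'}$ for an edge of the first kind, and $g_{x'}$ is a unit of $S^\alpha$. This proves self-duality for these edges. For the others it follows by counting factors $h_\alpha$. Finally we put $u_x=g_x^{-1}b_x$.
\end{proof}

\subsection{Indecomposable models and their morphisms}
Now let $y\in X$ be not anti-dominant. Choose a sequence of steps as in Lemma \ref{lem-X}(3), and apply the corresponding functors $\Theta_s$ to a model of Proposition \ref{prop-base}. By Lemma \ref{lem-X}(4) and Lemma \ref{lem-N}, the resulting model $M$ has the following properties:
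\begin{itemize}
\item each $x\ne y$ in its support satisfies $x\prec y$ and $\ell(x)<\ell(y)$;
\item $N_y(M)$ has a single basis vector $u_y$, of degree $0$, with $q_y(u_y,u_y)=1$.
\end{itemize}
The endomorphisms of $M$ of degree zero form a finite dimensional algebra. Choose a primitive idempotent $\epsilon$ in it with $\epsilon_y=1$. Then $\epsilon\epsilon^*\epsilon$ equals $1$ at $y$, so it is an automorphism of $\epsilon M$. Hence $\epsilon^*\colon\epsilon M\to\epsilon^*M$ is an isomorphism, and $\epsilon M$ is an orthogonal summand of $M$. We put $P_y=\epsilon M$.

For all $y\in X$ the model $P_y$ has the two properties above. In particular, $|P_y|$ maps onto $\rDelta_A(y.\lambda)$. An endomorphism of $P_y$ of degree zero that is non-zero at $y$ is invertible.

\begin{lemma}\label{lem-cell}
Let $M$ and $M'$ be models.
\begin{enumerate}
\item The map $\Hom(P_z,M)\to N_z(M)$, $f\mapsto f(u_z)$, is surjective. In particular, $q_z$ takes values in $S$ on $N_z(M)$.
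\item The linear forms on $N_\mu(|M|)$ induced by homomorphisms $|M|\to\rDelta_A(\mu)$ are exactly the forms $q(u,\cdot)$ with $u\in N_\mu(|M|)$. Here $q=\bigoplus_{x.\lambda=\mu}q_x$.
\item For each $z$ choose homogeneous morphisms $f_{z,i}\colon P_z\to M$ and $g_{z,j}\colon P_z\to M'$ that lift bases of $N_z(M)$ and $N_z(M')$. Then the $g_{z,j}f^*_{z,i}$ span $\Hom(M,M')$ over $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Surjectivity follows from \eqref{eq-lift} and Lemma \ref{lem-hom}. Moreover, $q_z(fu_z,gu_z)=(f^*g)_z\in S$.

(2) Let $z.\lambda=\mu$. A homomorphism $|M|\to\rDelta_A(\mu)$ lifts to $|P_z|$. The lift is an $A$-linear combination of morphisms $g\colon M\to P_z\gamma$, and such a $g$ induces the form $q(g^*u_z,\cdot)$. Conversely, if $f\colon P_x\to M$ with $x.\lambda=\mu$, then $f^*$ induces the form $q(fu_x,\cdot)$.

(3) Let $f\colon M\to M'$ be non-zero. Choose $z$ with $f_z\ne0$ such that $\mu=z.\lambda$ is minimal. Then $f$ maps $|M|$ into the submodule of $|M'|$ formed by the factors $\rDelta_A(\nu)$ with $\nu\not<\mu$. That submodule maps onto $N_\mu(|M'|)\otimes\rDelta_A(\mu)$. By (2), the map $f_z$ is a linear combination of the $(g_{z,j}f^*_{z,i})_z$ over $A$, and hence over $S$. Subtracting this combination kills $f_z$, and otherwise changes $f$ only at elements $x$ with $x.\lambda>\mu$. The support of $M$ is finite, so this process terminates.
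\end{proof}

We say that a statement holds \emph{above $r$} if it holds at all $x$ with $\ell(x)\ge r$. If $f=g$ above $r-1$, then $\Theta_sf=\Theta_sg$ above $r$. We call $P_y$ \emph{positive above $r$} if $N_x(P_y)$ lives in strictly positive degrees for all $x\ne y$ with $\ell(x)\ge r$.

\begin{lemma}\label{lem-pos}
Suppose that $P_y$ and $P_{y'}$ are positive above $r$. Let $f\colon P_y\to P_{y'}$ have degree $k\le0$. If $y=y'$ and $k=0$, then $f$ is a real scalar above $r$. Otherwise $f=0$ above $r$.
\end{lemma}

\begin{proof}
Use Lemma \ref{lem-cell}(3), with the identities as the lifts of $u_y$ and $u_{y'}$. The terms with $\ell(z)<r$ vanish above $r$. The others have positive degree unless $z=y=y'$.
\end{proof}

\section{The Hodge--Riemann relations}

\subsection{Polarized spaces}
Evaluation at $\ol x$ is a homomorphism $S\to\DR$. For a model $M$ we use it to define
$$
V_x(M)=N_x(M)\otimes_S\DR .
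$$
This space carries a symmetric form $q$. It is filtered by the images $V^{\le k}$ of the elements of degree at most $k$.

\begin{definition}
A filtered real vector space $V$ with a symmetric form $q$ is \emph{polarized of weight $w$} if the following holds for all $k$. The form is non-degenerate on $V^{\le k}$. The orthogonal complement $V^k$ of $V^{\le k-1}$ in $V^{\le k}$ is zero if $w-k$ is odd. If $w-k$ is even, then $(-1)^{(w-k)/2}q$ is positive definite on $V^k$.
\end{definition}

Negating the form changes the weight by $2$. We call a model \emph{pure of level $k$} if it is an orthogonal sum of models $(-1)^{(k-\ell(u))/2}P_u$ with $k-\ell(u)\in2\DZ_{\ge0}$.

Fix a $\CW_\lambda$-invariant scalar product on $\fa$, and let $c(x)\in\fa$ correspond to $\ol x$. Then $c(x)-c(s_\beta x)$ is a positive multiple of $\ol x(h_\beta)h_\beta$. So each model has an endomorphism $\omega_y$ of degree $2$ that acts at $x$ as $c(x)-c(y)$.

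For $n\ge0$ let $H(n,y)$ be the conjunction of the following two statements, in which $r=\ell(y)-n$.
\begin{enumerate}
\item[(a)] $P_y$ is positive above $r$. For $\ell(x)\ge r$ the space $V_x(P_y)$ is polarized of weight $\ell(y)-\ell(x)$.
\item[(b)] There are a pure model $F$ of level $\ell(y)-1$ and a morphism $d\colon P_y\to F$ of degree $1$ with $d^*d=\omega_y$ above $r$. For $x\ne y$ with $\ell(x)\ge r$, the map $d$ is injective on $V_x(P_y)$.
\end{enumerate}
We write $H(n)$ if $H(n,y)$ holds for all $y$, and we regard $H(-1)$ as empty. The statement $H(0)$ holds with $F=0$.

\subsection{A family of forms}
Fix $s\in\Sigma$ and write $\Theta=\Theta_s$, $h=h_s$. By Lemma \ref{lem-N} there is for each $x$ a natural isomorphism
\begin{equation}\label{eq-ker}
\ker\bigl(m\colon V_x(\Theta M)\to V_x(M)\bigr)\cong V_{sx}(M).
\end{equation}
If $sx\prec x$, it preserves forms and filtrations. If $sx=x$, it is given by $m^*$, and it shifts the filtration by $1$. In both cases $m$ maps $V_x(\Theta M)^{\le k}$ onto $V_x(M)^{\le k+1}$.

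Suppose that $sx\preceq x$, and put $a=-\ol x(h)\ge0$. For $\zeta\ge0$ we define a form on $V_x(\Theta M)$ by
$$
q_\zeta(v,v')=q(v,v')-\zeta q(mv,mv').
$$
The maps $\Theta f$ and $\Theta f^*$ are adjoint for $q_\zeta$, and
\begin{equation}\label{eq-madj}
q_\zeta(v,m^*v')=(1+\zeta a)\,q(mv,v').
\end{equation}

\begin{lemma}\label{lem-inv}
Suppose that $su\preceq u$ and that $P_u$ is positive above $r$. There is a morphism $\iota\colon P_u\to\Theta P_u$ of degree $-1$ with $m\iota=1$ that has the following properties.
\begin{enumerate}
\item Above $r$ we have $\iota^*\iota=0$, and $\iota^*v=0$ implies $v=\iota mv$. This holds in $N_x(\Theta P_u)$ as well as in $V_x(\Theta P_u)$.
\item Let $\ell(x)\ge r$ and $sx\preceq x$. If $V_x(P_u)$ is polarized of weight $w-1$, then $(V_x(\Theta P_u),q_\zeta)$ is polarized of weight $w$ for all $\zeta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $m\colon N_u(\Theta P_u)\to N_u(P_u)$ is surjective. By Lemma \ref{lem-cell}(1) we find $\iota$ such that $m\iota$ equals $1$ at $u$. Then $m\iota$ is invertible, so we can arrange that $m\iota=1$.

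The Gram matrix of $(\iota,m^*)\colon P_u\oplus P_u\to\Theta P_u$ is $\left(\begin{smallmatrix}\iota^*\iota&1\\1&h\end{smallmatrix}\right)$. It is invertible, since $1-h\iota^*\iota$ has degree zero and equals $1$ at $u$. So $(\iota,m^*)$ is split injective, and a comparison of total ranks shows that it is an isomorphism. By Lemma \ref{lem-pos}, $\iota^*\iota=0$ above $r$. Then $\iota^*(\iota v_1+m^*v_2)=v_2$, which gives (1).

The maps $\iota$ and $m^*+\zeta^{-1}(1+\zeta a)\iota$ have $q_\zeta$-orthogonal images. They shift the filtration by $-1$ and $1$, and they multiply the form by $-\zeta$ and $\zeta^{-1}(1+\zeta a)$. This gives (2).
\end{proof}

\subsection{Crossing a wall upwards}
In this subsection we assume $H(n-1)$ and $H(n,y)$, and we suppose that $sy\succ y$. Put $r=\ell(sy)-n$.

Take $d\colon P_y\to F$ from $H(n,y)$. Write $F=F'\oplus F''$, where $F'$ collects the $P_u$ with $su\succ u$. Write $d=(d',d'')$ accordingly. By $H(n-1)$, statement (a) holds above $r-1$ for each $P_u$ that occurs in $F$.

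We have $c(y)-c(sy)=bh$ with $b>0$. For $\ell(x)\ge r$ the map $\Theta(d^*d)$ acts on the two summands of $(\Theta P_y)_x$ as $c(x)-c(y)$ and $c(x)-c(sy)$. The map $m^*m$ acts on them as $h$ and $0$. Hence
\begin{equation}\label{eq-squares}
(\Theta d)^*\Theta d+b\,m^*m=\omega_{sy}\quad\text{above }r.
\end{equation}
From \eqref{eq-ker} and the injectivity of $d$ we also obtain:
\begin{equation}\label{eq-inj}
(\Theta d,m)\text{ is injective on }V_x(\Theta P_y)\text{ if }x\ne sy\text{ and }\ell(x)\ge r.
\end{equation}

\begin{proposition}\label{prop-zeta}
Let $\ell(x)\ge r$ and $sx\preceq x$. Then $(V_x(\Theta P_y),q_\zeta)$ is polarized of weight $w=\ell(sy)-\ell(x)$ for all $\zeta\ge0$.
\end{proposition}

\begin{proof}
We use induction on $n$. The case $x=sy$ is clear, and it settles $n=0$. So let $n>0$ and $x\ne sy$. Put $V=V_x(\Theta P_y)$ and $V_0=V_x(P_y)$. The space $V_0$ is polarized of weight $w-1$. By \eqref{eq-ker}, the filtration of $V$ jumps only at numbers $k\equiv w$ modulo $2$. Fix such a $k$, and put $\varepsilon=(-1)^{(w-k)/2}$.

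We first show that $q_\zeta$ is non-degenerate on $V^{\le k}$. Let $v$ lie in its radical. By \eqref{eq-madj}, the vector $mv\in V_0^{\le k+1}$ is orthogonal to $V_0^{\le k-1}$. So it lies in $V_0^{k+1}$, where the form is definite of sign $-\varepsilon$. As $\omega_{sy}$ acts on $V$ by a scalar, \eqref{eq-squares} gives
\begin{equation}\label{eq-zero}
0=q_\zeta(\Theta d\,v,\Theta d\,v)+b(1+\zeta a)\,q(mv,mv).
\end{equation}

Suppose that $\zeta>0$. Then $(V_x(\Theta F),q_\zeta)$ is polarized of weight $w-1$. This holds for $F'$ by induction and for $F''$ by Lemma \ref{lem-inv}. By adjointness, $\Theta d\,v$ lies in $V_x(\Theta F)^{k+1}$. So both terms in \eqref{eq-zero} are values of definite forms of sign $-\varepsilon$. Hence $\Theta d\,v=0$ and $mv=0$, and $v=0$ by \eqref{eq-inj}.

Suppose that $\zeta=0$. The morphism $\iota^*\Theta d''$ has degree zero. By adjointness it sends $v$ into the radical of $V_x(F'')^{\le k}$, which is zero. By Lemma \ref{lem-inv}(1) we have $\Theta d''v=\iota d''mv$, and this vector is isotropic. So \eqref{eq-zero} holds with $d'$ in place of $d$. By induction, $(V_x(\Theta F'),q_0)$ is polarized of weight $w-1$. As before we get $\Theta d'v=0$ and $mv=0$. Then $\Theta d''v=0$ as well, and $v=0$.

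It follows that the signature of $q_\zeta$ on $V^{\le k}$ does not depend on $\zeta\ge0$. We compute it for large $\zeta$. It suffices to show that
\begin{equation}\label{eq-sig}
\operatorname{sig}V^{\le k}-\operatorname{sig}V^{\le k-2}=\varepsilon\dim(V^{\le k}/V^{\le k-2}).
\end{equation}

Let $sx\prec x$. The space $V_1=V_{sx}(P_y)$ is polarized of weight $w$. The orthogonal complement of $V_1^{\le k}$ in $V^{\le k}$ does not depend on $\zeta$, and $m$ maps it isomorphically onto $V_0^{\le k+1}$. For large $\zeta$ we therefore have $\operatorname{sig}V^{\le k}=\operatorname{sig}V_1^{\le k}-\operatorname{sig}V_0^{\le k+1}$. So the left hand side of \eqref{eq-sig} is $\varepsilon(\dim V_1^k+\dim V_0^{k+1})$, as required.

Let $sx=x$, so that $a=0$. The kernel $m^*V_0^{\le k-1}$ of $m$ on $V^{\le k}$ is isotropic. By \eqref{eq-madj}, the map $m$ identifies its orthogonal space modulo itself with $V_0^{k+1}$. For large $\zeta$ we therefore have $\operatorname{sig}V^{\le k}=\varepsilon\dim V_0^{k+1}$. So the left hand side of \eqref{eq-sig} is $\varepsilon(\dim V_0^{k+1}+\dim V_0^{k-1})$, as required.
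\end{proof}

\begin{proposition}\label{prop-dec}
There are a pure model $G$ of level $\ell(sy)$, in which $P_{sy}$ occurs once, and a morphism $j\colon G\to\Theta P_y$ of degree zero such that $j^*j=1$ and $jj^*=1$ above $r$. Moreover, part \textup{(a)} of $H(n,sy)$ holds.
\end{proposition}

\begin{proof}
Let $\ell(z)\ge r$. Then $V_z(\Theta P_y)$ is polarized of weight $\ell(sy)-\ell(z)$. For $sz\preceq z$ this is Proposition \ref{prop-zeta}. For $sz\succ z$ it follows from the case of $sz$, by Lemma \ref{lem-N}(3) and \eqref{eq-swap}. By Lemma \ref{lem-N}, the lattice $N_z(\Theta P_y)$ lives in degrees $\ge0$.

So the degree zero part of $N_z(\Theta P_y)$ has an orthogonal basis of vectors of norm $(-1)^{(\ell(sy)-\ell(z))/2}$. We lift these vectors to morphisms $P_z\to\Theta P_y$ of degree zero, for all $z$ with $\ell(z)\ge r$. Together they define $G$ and $j$. The component $j_0\colon P_{sy}\to\Theta P_y$ is split injective, as $j_0^*j_0$ equals $1$ at $sy$.

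Suppose that $z\ne sy$ and that $N_z(P_{sy})$ contains a non-zero vector of degree zero. Lift it to $f\colon P_z\to P_{sy}$. By definiteness, $f^*j_0^*j_0f$ is non-zero at $z$, hence invertible. Then $P_z$ is a summand of the indecomposable model $P_{sy}$, which is impossible. So $P_{sy}$ is positive above $r$. The other summands of $G$ are positive above $r$ by $H(n-1)$.

Now Lemma \ref{lem-pos} gives $j^*j=1$ above $r$. Apply Lemma \ref{lem-cell}(3) to the identity of $\Theta P_y$. Above $r$ only lifts of degree zero contribute, so there the identity factors through $j$. Hence $jj^*=1$ above $r$. Thus $V_z(P_{sy})$ is a filtered orthogonal summand of $V_z(\Theta P_y)$, and it is polarized of the same weight.
\end{proof}

\subsection{The induction}

\begin{theorem}\label{thm-HR}
The statement $H(n)$ holds for all $n$. The characters $\cha P_y$ form a periodic family.
\end{theorem}

\begin{proof}
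Let $n\ge1$ and assume $H(n-1)$. By Lemma \ref{lem-X}(3) it suffices to prove $H(n,y)$ for anti-dominant $y$, and to deduce $H(n,sy)$ from $H(n,y)$ if $sy\succ y$.

Let $y$ be anti-dominant. Part (a) follows from Proposition \ref{prop-base}, since $\ol x(h_\alpha)>0$ for $\alpha\in R_x$. For each $z\in\CW_\lambda y$ with $\ell(z)=\ell(y)-1$, lift the basis vector of $N_z(P_y)$ to a morphism $f_z\colon P_z\to P_y$ of degree $1$. By Lemma \ref{lem-cell}(3) we have
$$
\omega_y=g\cdot\mathrm{id}+\sum_zb_zf_zf_z^*\qquad\text{with }g\in\fa,\ b_z\in\DR .
$$
Evaluating at $y$ gives $g=0$. We have $z=s_\alpha y$ with $R_z=\{\alpha\}$. Evaluating at $z$ gives $c(z)-c(y)=b_zh_\alpha$, so $b_z>0$. Then $d=(\sqrt{b_z}f^*_z)_z$ satisfies $d^*d=\omega_y$. For $x\in\CW_\lambda y$ with $x\ne y$, the vectors $c(x)$ and $c(y)$ are distinct and have the same length. So $\omega_y$ acts on $V_x(P_y)$ by a positive number, and $d$ is injective on it. This proves (b).

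Now assume $H(n,y)$ and $sy\succ y$. We use the notation of the previous subsection. Part (a) of $H(n,sy)$ is contained in Proposition \ref{prop-dec}. Apply that proposition with $n-1$ to the summands of $F'$. This gives a pure model $G'$ of level $\ell(y)$ and a morphism $j'\colon G'\to\Theta F'$ with $j'j'^*=1$ above $r$. Define
$$
\widetilde d=(j'^*\,\Theta d',\ \sqrt b\,m)\circ j_0\colon P_{sy}\to G'\oplus P_y .
$$
The target is pure of level $\ell(y)$. By Lemma \ref{lem-pos}, the degree zero morphism $\iota^*(\Theta d'')j_0\colon P_{sy}\to F''$ vanishes above $r$. By Lemma \ref{lem-inv}(1) we have
$$
(\Theta d'')j_0=\iota d''mj_0\quad\text{above }r .
$$
Since $\iota^*\iota=0$ above $r$, equation \eqref{eq-squares} yields $\widetilde d^*\widetilde d=\omega_{sy}$ above $r$. If $\widetilde dv=0$, then $j_0v$ is killed by $\Theta d'$ and by $m$, hence also by $\Theta d''$. So \eqref{eq-inj} gives the required injectivity. This proves $H(n)$.

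Condition (1) of Definition \ref{def-per} now follows from (a), and condition (2) from Proposition \ref{prop-base}. For large $n$ the map $j$ of Proposition \ref{prop-dec} is an isomorphism. Together with Lemma \ref{lem-N}, this gives condition (3).
\end{proof}

In particular, $\cha P_y=p_y$. So the $p_{x,y}$ have non-negative coefficients, and they vanish unless $x\preceq y$.

\section{The multiplicity formula and the Jantzen filtration}

Let $\mu$ be critical. We make $T=\DC[t]_{(t)}$ into an $A$-algebra by $H\mapsto t\langle\mu+\rho,H\rangle$ for $H\in\fh$. Consider the preimage of $t^k\rnabla_T(\mu)$ under the canonical map $\rDelta_T(\mu)\to\rnabla_T(\mu)$, and let $\rDelta(\mu)^k$ be its image in $\rDelta(\mu)$. This is the \emph{Jantzen filtration in the direction $\mu+\rho$}.

For $x\in X$ and a weight $\nu$ there are only finitely many $y\succeq x$ with $y.\lambda\ge\nu$. So the unitriangular matrix $(p_{x,y}(1))$ has an inverse $(a_{x,y})$, and the sum in part (3) below is well defined.

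\begin{theorem}\label{thm-main}
Let $\lambda$ be any anti-dominant critical weight, let $y\in X$, and let $\mu$ be any critical weight.
\begin{enumerate}
\item We have
$$[\rDelta(\mu):L(y.\lambda)]=\sum_{x\in X,\ x.\lambda=\mu}p_{x,y}(1).$$
\item The layers of the Jantzen filtration of $\rDelta(\mu)$ are semisimple, and
$$\sum_{k\ge0}[\rDelta(\mu)^k/\rDelta(\mu)^{k+1}:L(y.\lambda)]\,v^k=\sum_{x\in X,\ x.\lambda=\mu}p_{x,y}(v).$$
\item With $\beta$ running over the positive real roots of $\hfg$, we have
$$\cha L(y.\lambda)=\frac{\sum_{x\succeq y}a_{y,x}\,e^{x.\lambda}}{\prod_\beta(1-e^{-\beta})}.$$
\end{enumerate}
\end{theorem}

\subsection{The projective covers}

\begin{lemma}\label{lem-cover}
The module $|P_y|$ is the projective cover of $L(y.\lambda)$. Modulo the maximal ideal of $A$, each non-invertible homomorphism $|P_{y'}|\to|P_y|$ is a linear combination of morphisms of positive degree.
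\end{lemma}

\begin{proof}
A lift $P_{y\gamma}\to P_y\gamma$ of the top basis vector is split injective, hence an isomorphism. By Theorem \ref{thm-HR} and Lemma \ref{lem-pos}, the module $\bigoplus_\gamma\Hom(P_{y'},P_y\gamma)$ lives in degrees $\ge0$. Its degree zero part is spanned by an isomorphism if $y'.\lambda=y.\lambda$, and it vanishes otherwise. With Lemma \ref{lem-hom} this proves the second claim. It also shows that the endomorphism ring of $|P_y|$ is local. As $|P_y|$ is projective and maps onto $\rDelta_A(y.\lambda)$, the first claim follows.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Lemma \ref{lem-cover} and Theorem \ref{thm-AF}(2), the multiplicity in (1) is the rank of $N_\mu(|P_y|)$. This rank is given by Lemma \ref{lem-hom} and Theorem \ref{thm-HR}, which proves (1).

The $p_{x,y}$ are invariant under $\Gamma$. So part (1), for all orbits, gives
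$$
\cha\rDelta(x.\lambda)=\sum_{y\in X}p_{x,y}(1)\cha L(y.\lambda).
$$
Inverting this and using Theorem \ref{thm-AF}(1) proves (3).

For (2) we can assume that $\mu\in\hCW_\lambda.\lambda$. Put $N=N_\mu(|P_y|)$. By Lemma \ref{lem-cell}(2), the map
$$
\Hom(|P_y|,\rDelta_A(\mu))\to\Hom(|P_y|,\rnabla_A(\mu))
$$
is identified with the map $N\to\Hom_A(N,A)$ given by $q$. The functor $\Hom(|P_y|,\cdot)$ is exact and commutes with $\cdot\otimes_AT$. So it carries the Jantzen filtration to the filtration defined by the form $q$ on $N\otimes_AT$.

If $x.\lambda=\mu$, then the map $S\to T$ is evaluation at $t\ol x$. As $V_x(P_y)$ is polarized, $N_x(P_y)$ has a homogeneous basis that is orthogonal over $T$, and in which a vector of degree $k$ has norm $\pm t^k$. Hence $\Hom(|P_y|,\rDelta(\mu)^k)$ is the part of degree $\ge k$ of
$$
\Hom(|P_y|,\rDelta(\mu))=\bigoplus_{x.\lambda=\mu}N_x(P_y)\otimes_S\DC ,
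$$
where $\fa$ acts on $\DC$ by zero. This gives the formula in (2).

Under this identification, precomposition with a morphism $f$ acts as $f^*$. By Lemma \ref{lem-cover}, a map from $|P_y|$ to a layer therefore vanishes on the image of each non-invertible homomorphism $|P_{y'}|\to|P_y|$. These images span the maximal submodule of $|P_y|$. So each map from $|P_y|$ to a layer has simple or zero image. Each layer is the sum of such images, so it is semisimple.
\end{proof}

\end{document}
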